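\documentclass[11pt]{amsart}
\usepackage{amssymb,bm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{{\bm k}}
\newcommand{\co}{\mathcal O}
\newcommand{\ok}{{\mathcal O_\kk}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\hZ}{\widehat{\mathcal Z}}
\newcommand{\hN}{\widehat{\mathcal N}}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\hQ}{\widehat{\mathcal Q}}
\newcommand{\ba}{\mathbf a}
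\newcommand{\bW}{\mathbf W}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sE}{\mathsf E}
\newcommand{\tot}{\mathrm{tot}}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Cha}{\widehat{\operatorname{Ch}}}
\newcommand{\bsum}{\sideset{}{^\partial}\sum}
\renewcommand{\Im}{\operatorname{Im}}

\title[Modularity of arithmetic cycles]{Modularity of generating series of arithmetic cycles on compactified unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define arithmetic special cycles of every codimension, with explicit boundary terms, on the toroidal compactification of the Kr\"amer model of a unitary Shimura variety of signature $(n-1,1)$. We prove that their generating series is a hermitian modular form. No prime is inverted, and the singular coefficients are included. The proof starts from the case of divisors, which is due to Bruinier, Howard, Kudla, Rapoport and Yang.
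\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bruinier, Howard, Kudla, Rapoport and Yang \cite{BHKRY} showed that the arithmetic special divisors on a compactified unitary Shimura variety are the Fourier coefficients of an elliptic modular form. Kudla's conjectures \cite{Ku} predict a similar statement in each codimension $r$, with a unitary group of signature $(r,r)$ in place of $\SL_2$. We prove this statement for the same integral models.

\subsection{Statement of the main results}

Let $\kk\subset\C$ be an imaginary quadratic field of odd discriminant $-D$, with quadratic character $\chi$, and let $n\ge2$. In the notation of \cite[\S2.3]{BHKRY} put
\[
\cS=\mathcal M_{(1,0)}\times_\ok\mathcal M^{\mathrm{Kra}}_{(n-1,1)}.
\]
This regular stack parametrizes pairs $(A_0,A)$ of principally polarized abelian schemes with $\ok$-action, of dimensions $1$ and $n$. It is the disjoint union of the Kr\"amer models attached to the self-dual hermitian lattices of signature $(n-1,1)$. Let $\cS^*$ be its toroidal compactification. The boundary component with cusp label $\Phi$ is a finite quotient of an abelian scheme $\cB_\Phi=E\otimes_\ok L_0$. Here $E$ is the universal CM elliptic curve, and $L_0$ is a positive definite self-dual lattice of rank $n-2$ depending on $\Phi$.

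Fix $1\le r\le n$. Write $\mathcal H_r$ for the hermitian half-space of matrices $\tau$ with $v=(\tau-\tau^*)/2i>0$, and set $q^T=e^{2\pi i\tr(T\tau)}$. Let $\Gamma_0^{(r)}(D)$ be the group of $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in $\SU(r,r)\cap\GL_{2r}(\ok)$ with $c\equiv0\pmod D$. A continuous function $F$ on $\mathcal H_r$ is \emph{modular of weight $n$} if it is bounded by a power of $2+\|v\|+\|v^{-1}\|$ and
\begin{equation}\label{law}
F(\gamma\tau)=\chi(\det d)^n\det(c\tau+d)^nF(\tau)
\end{equation}
for all $\gamma\in\Gamma_0^{(r)}(D)$. We read $\det d$ in $\ok/(\sqrt{-D})=\Z/D\Z$.

Each $T\in\Herm_r(\ok)$ determines a class $\cZ^*(T)\in\Ch^r_\Q(\cS^*)$, defined in \S\ref{ss:truncated}. It is the derived Kudla--Rapoport cycle of $r$-tuples of homomorphisms $A_0\to A$ with Gram matrix $T$, extended across the boundary. It vanishes unless $T\ge0$.

For $x\in L_0$ let $\mathcal Q(x)$ be the divisor class on $\cB_\Phi$ obtained by pulling back the zero section along $\langle\cdot,x\rangle:\cB_\Phi\to E$. It is a hermitian form in $x$, and so is defined for all $x\in L_{0\R}$. Let $N^r\subset\Ch^r_\Q(\cS^*)$ be the finite dimensional space spanned by the pushforwards of products of $r-1$ classes $\mathcal Q(x)$ with $x\in L_0$, for all $\Phi$.

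\begin{bigtheorem}\label{ThmA}
The series $\sum_T\cZ^*(T)q^T$ is a holomorphic modular form of weight $n$ with values in $\Ch^r_\Q(\cS^*)/N^r$. In particular it is modular in $\Ch^r_\Q(\cS)$, and there are classes $\cB(T)\in N^r$ for which
\[
\sum_{T\ge0}\big(\cZ^*(T)+\cB(T)\big)\,q^T
\]
is a holomorphic modular form of weight $n$ with values in $\Ch^r_\Q(\cS^*)$.
\end{bigtheorem}

As usual, this means that every linear functional turns the series into a scalar modular form.

Our main result lifts Theorem \ref{ThmA} to the arithmetic Chow group. In \S\ref{ss:total} we define classes
\[
\hZ^\tot(T,v)\in\Cha^r_\C(\cS^*)
\]
for all $T\in\Herm_r(\ok)$ and all $v>0$. They have the following properties.
\begin{enumerate}
\item The underlying cycle class is $\cZ^*(T)+\cB(T,v)$, where
\[
\cB(T,v)=\frac1{\det v}\sum_\Phi i_{\Phi*}\sum_{\substack{x\in L_0^r\\ Q(x)=T}}\ \sum_{j=1}^r\frac{\ft^{\,j-1}}{(4\pi)^j}\,\sigma_{r-j}(x,v).
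\]
Here $\sigma_i(x,v)$ is the $i$-th elementary symmetric function of the values of $\mathcal Q$ on the $r$ components of $xv^{1/2}$. The class $-\ft$ is the trace of $\mathcal Q$, and $i_{\Phi*}$ is pushforward from the boundary.
\item The curvature is the $T$-th coefficient of the Kudla--Millson theta form.
\item If $\det T\neq0$, then outside an arbitrarily small neighborhood of the boundary the Green current may be taken to be that of Garcia and Sankaran \cite{GS}.
\item For $r=1$ they are the classes $\hZ^\tot_{\mathrm{Kra}}(m,v)$ of \cite[\S7.4]{BHKRY}.
\end{enumerate}

We call a linear functional on $\Cha^r_\C(\cS^*)$ \emph{continuous} if, on the classes $(0,g)$, it is given by pairing the current $g$ with a smooth form on $\cS^*(\C)$. Such functionals separate points.

\begin{bigtheorem}\label{ThmB}
For all $n\ge2$ and $1\le r\le n$, the series
\[
\widehat\phi_r(\tau)=\sum_{T\in\Herm_r(\ok)}\hZ^\tot(T,v)\,q^T
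\]
is modular of weight $n$. That is, for every continuous functional $\alpha$, the series $\sum_T\alpha(\hZ^\tot(T,v))q^T$ converges absolutely and locally uniformly on $\mathcal H_r$, and its sum is modular of weight $n$.
\end{bigtheorem}

\begin{remark}
The case $r=1$, $n\ge3$ is \cite[Theorem B]{BHKRY}, in the equivalent non-holomorphic form provided by Ehlen and Sankaran \cite{ES}. We use it as an input, and we keep its hypotheses on the discriminant and the level. He, Shi and Yang \cite{HSY} deduced from it the case $r=1$, $n=2$.
\end{remark}

\begin{remark}
For $r>1$, modularity in the Chow group of the open complex Shimura variety was proved by Raum \cite{Ra}, after work of W.~Zhang \cite{Zh}, Liu \cite{Liu}, Bruinier--Raum \cite{BR} and Xia \cite{Xia}. The convergence theorem needed for this was obtained independently by Pollack \cite{Po}. Greer and Tayou \cite{GT} found boundary corrections and proved modularity in the cohomology of the complex compactification for $r\le(n-2)/2$. Theorem \ref{ThmA} proves their Conjecture 1.1 for our Shimura varieties, and does so over $\ok$. An extension of Kudla--Millson theory to these compactifications is announced in \cite{Ho26}.

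For orthogonal groups, Howard and Madapusi \cite{HM} proved modularity in the Chow groups of open integral models. Sankaran \cite{Sa} proved that certain Fourier--Jacobi coefficients of the arithmetic series on the generic fiber are Jacobi forms.
\end{remark}

\begin{remark}
By Theorem \ref{ThmA} the underlying cycles span a finite dimensional space. The Banach--Steinhaus theorem then shows that $\widehat\phi_r$ is a function $\mathcal H_r\to\Cha^r_\C(\cS^*)$, and that its Petersson product with a cusp form of weight $n$ is a class in $\Cha^r_\C(\cS^*)$. Thus there is an arithmetic theta lift in every codimension. For $r=n$, the arithmetic degrees of the $\hZ^\tot(T,v)$ are the coefficients of a scalar modular form. We do not compare this form with the derivative of an Eisenstein series.
\end{remark}

\subsection{Outline of the proof, part I: Fourier--Jacobi coefficients}

Following \cite{Zh}, we first fix a block $T_2$ of $T$ of size $r-1$, and prove that the resulting partial sum satisfies \eqref{law} for a copy of $\Gamma_0(D)\subset\SL_2(\Z)$. As in \cite{Sa}, the sum splits into theta series and a generating series of divisors on the cycle attached to $T_2$. There are two difficulties.

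The first is that the Green currents are singular along the boundary. We replace the Petersson metric by a metric that is flat above height $2R$, add an explicit boundary class, and let $R\to\infty$. Poisson summation shows that all errors are exponentially small in $R$.

The second is that the cycle attached to $T_2$ need not be flat or reduced, and its generic fiber is a Shimura variety whose lattice is not self-dual. So \cite{BHKRY} does not apply to it. However, each curve in this cycle maps to Kr\"amer models of higher dimension in many ways, indexed by neighbors of a fixed positive definite lattice. Applying \cite{BHKRY} on all of these gives enough linear relations to prove modularity of the degrees on the curve. Degrees on curves, together with curvature forms, detect everything we need.

\subsection{Outline of the proof, part II: convergence}

The Fourier--Jacobi coefficients now have the expected symmetries, and it remains to bound the Fourier coefficients. We use Pollack's method \cite{Po}, which combines a quantitative Sturm bound with reduction theory. Our series is not holomorphic, and we know its expansion at only one cusp of $\Gamma_0(D)$. The Phragm\'en--Lindel\"of principle deals with both problems.

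\subsection{Organization}

In \S\ref{s:cycles} we define the cycles, in \S\ref{s:green} their Green currents, and in \S\ref{s:boundary} their boundary terms. The series of divisors on a special cycle is treated in \S\ref{s:divisors}. The main theorems are proved in \S\ref{s:modularity}.

\subsection{Notation}\label{ss:notation}

A lattice is a finitely generated projective $\ok$-module. Hermitian forms are linear in the first variable, $Q(x)=\langle x,x\rangle$, and $\Lambda^\vee$ is the hermitian dual of $\Lambda$. We put $\delta=\sqrt{-D}$ and $dd^c=\frac i{2\pi}\partial\bar\partial$. The letter $C$ denotes a constant that may change from line to line.

We allow any lattice $M$ of rank $r$ in place of $\ok^r$. Then $T$ is an $\ok$-valued hermitian form on $M$, and $w=v^{-1}$ is a positive definite form on $M_\R$. A tuple of vectors is a linear map $x$ defined on $M$, and $Q(x)$ is the pulled back form. For a sublattice $K\subset M$ and a basis $a_i\in K$ of $K_\Q$, put
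\[
\det(w|K)=\det\big(w(a_i,a_j)\big)\big/\big[K:\textstyle\sum\ok a_i\big].
\]
Our constructions will be functorial for isomorphisms of $M$, and hence invariant under $\GL(M)$. They will also be compatible with the \emph{twist} $(A_0,M)\mapsto(A_0\otimes\mathfrak a,M\otimes\mathfrak a^{-1})$ by a rank one lattice $\mathfrak a$ with its self-dual form. So in a decomposition $M=M_1\oplus M_2$ with $M_1$ of rank one, we may assume that $M_1=\ok$.

Cycles have rational or complex coefficients, and we use the intersection theory of \cite{Fu,Kr}. Let $\mathcal X$ be a proper $\ok$-stack with smooth generic fiber. Then $\Cha_\C(\mathcal X)$ is the space of pairs $(Z,g)$, with $Z$ a cycle and $g$ any current of the appropriate type on $\mathcal X(\C)$, modulo arithmetic rational equivalence and the images of $\partial$ and $\bar\partial$; see \cite{GiSo,Mo}. The Gillet--Soul\'e group is the subspace on which the curvature $dd^cg+\delta_Z$ is smooth. Hermitian line bundles act by commuting operators, and we omit proper pushforwards from the notation.

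Write $\ba(g)=(0,g)$. The kernel of $\ba$ is closed, being the sum of $\mathrm{im}\,\partial+\mathrm{im}\,\bar\partial$ and a finite dimensional space. This is why continuous functionals separate points. For an ideal $\mathfrak c\subset\ok$ we have $(\mathrm{div}\,\mathfrak c,0)=\ba(\log\mathrm N\mathfrak c)$.

\section{Special cycles}\label{s:cycles}

In this section we define the fundamental class of a special cycle, and compute its intersection with a special divisor.

\subsection{Coordinates at the boundary}\label{ss:coordinates}

Each component of $\cS(\C)$ is a quotient of the space $\cD$ of negative lines in $V=L_\R$, for a self-dual lattice $L$ of signature $(n-1,1)$. The line bundle $\bm\omega$ of \cite[\S2.4]{BHKRY} is the tautological bundle on $\cD$, and $x\in V$ defines a section $s_x(z)=\langle z,x\rangle$ of $\bm\omega^{-1}$. By a metric on $\bm\omega$ we mean a squared norm, such as
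\[
h_\infty(z)=|Q(z)|/4\pi.
\]

We recall the charts of \cite[\S\S3.7, 3.9]{BHKRY}. A complex boundary component corresponds to a rational isotropic line $J\subset V$, and $L_0=(L\cap J^\perp)/(L\cap J)$. Write the corresponding fiber of $E$ as $\C/\mathfrak b$, with $\mathfrak b$ of covolume $\nu$. There are coordinates $(\xi,z_0)\in\C\times L_{0\R}$ and a frame of $\bm\omega$ with the following properties. The function $e^{2\pi i\xi}$ is a local equation for the boundary, $z_0$ uniformizes $\cB_\Phi(\C)$, and
\begin{equation}\label{height}
h_\infty=\frac{\nu y}{4\pi^2},\qquad y=4\pi\Im(\xi)-\frac\pi\nu Q(z_0).
\end{equation}
As $\tilde x$ runs over the lifts of $x\in L_0$ to $L\cap J^\perp$, the function $s_{\tilde x}$ runs over $\langle z_0,x\rangle+\mathfrak b$.

Fix a smooth nondecreasing function $f$ with $f(y)\le y$, which equals $y$ for $y\le1$ and is constant for $y\ge2$. For large $R$ put
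\[
f_R=Rf(y/R),\qquad h_R=h_\infty\cdot f_R/y
\]
near the boundary, and $h_R=h_\infty$ elsewhere. The metric $h_R\le h_\infty$ is smooth on $\cS^*(\C)$, and is constant in our frame for $y\ge2R$.

A function or form near the boundary is \emph{decaying} if all its derivatives in $(\xi,z_0)$ are $O(e^{-cy})$ for some $c>0$. A metric on a line bundle is \emph{good} if its logarithm differs from that of a smooth metric by a decaying function.

\subsection{The normal bundle}

Let $\Lambda$ be a positive definite integral hermitian lattice of rank $j$. Let $\cZ^*(\Lambda)$ classify isometric maps $x:\Lambda\to\Hom_\ok(A_0,A)$, where along the boundary $A$ means the universal semi-abelian scheme. This stack is finite and unramified over $\cS^*$. In the formal chart at $\Phi$ it is the pullback of
\begin{equation}\label{boundary cycle}
\bigsqcup_{x:\Lambda\to L_0}\cZ_\Phi(x),\qquad\cZ_\Phi(x)=\ker(E\otimes L_0\to E\otimes\Lambda^\vee);
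\end{equation}
see \cite[\S\S3.6--3.7]{BHKRY} and \cite{HSY}. So it is flat of codimension $j$ near the boundary, and its own boundary is flat. Its generic fiber is smooth of codimension $j$.

Let $\Exc$ be the exceptional divisor of $\cS^*$, and put
\[
\cN=\bm\omega^{-1}\otimes\co(\Exc-\mathrm{div}\,\delta).
\]
By \cite[Proposition 3.5.1 and \S3.9]{BHKRY}, the restriction of $\cN$ to a boundary chart is $\Lie(E)$, and our frame corresponds to the uniformization $\C/\mathfrak b$. The next lemma is essentially contained in \cite{Ho19,HSY}. We give the proof in order to fix the normalization.

\begin{lemma}\label{lem:conormal}
There is a canonical surjection from $\overline\Lambda\otimes_\ok\cN^{-1}$ to the conormal sheaf of $\cZ^*(\Lambda)\to\cS^*$. It is compatible with inclusions of lattices, and is given by $a\mapsto ds_{x(a)}$ in the complex fiber. If $j=1$ it is an isomorphism, and $\cZ^*(\Lambda)$ is \'etale locally a disjoint union of Cartier divisors.
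\end{lemma}

\begin{proof}
The element $\overline\epsilon$ of \cite[\S1.7]{BHKRY} kills Kr\"amer's subsheaf $\mathcal F\subset\Lie(A)$, and acts by $\pm\delta$ on the quotient. Its zero locus in $\mathcal M^{\mathrm{Pap}}_{(n-1,1)}$ is the locus $\delta=0$ in the \'etale $\ok$-stack $\mathcal M_{(n,0)}$. This is reduced, and so is the singular locus. Hence the zero scheme of $\overline\epsilon:\Lie(A)/\mathcal F\to\Lie(A)$ on $\cS$ is $\Exc$. This map therefore factors through a line subbundle $\mathcal G\subset\Lie(A)$, and $\mathcal G\to\Lie(A)/\mathcal F$ has divisor $\mathrm{div}\,\delta-\Exc$. It follows that
\[
\cN=\underline\Hom(F^0H_1^{\mathrm{dR}}(A_0),\mathcal G).
\]

Let $\mathcal I$ be the ideal of a local branch of the cycle. The obstruction to extending $x(a)$ modulo $\mathcal I^2$ is a map $F^0H_1^{\mathrm{dR}}(A_0)\to\mathcal I/\mathcal I^2\otimes\Lie(A)$. Its source is $\overline\epsilon H_1^{\mathrm{dR}}(A_0)$, so it takes values in $\mathcal I/\mathcal I^2\otimes\mathcal G$. These obstructions are conjugate linear in $a$, they generate $\mathcal I/\mathcal I^2$, and over $\C$ they are the $s_{x(a)}$. In the boundary charts the map is the derivative of the homomorphism in \eqref{boundary cycle}. The last claim follows from Nakayama's lemma and the regularity of $\cS^*$.
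\end{proof}

The lemma embeds the normal cone of $\cZ^*(\Lambda)$ in a vector bundle of rank $j$. Intersecting the cone with the zero section gives a class $[\cZ^*(\Lambda)]$ of dimension $n-j$ on $\cZ^*(\Lambda)$. For any decomposition $\Lambda=\bigoplus\mathfrak a_i$ into rank one modules, it is the part of the refined intersection product of the divisors $\cZ^*(\mathfrak a_i)$ that lies on $\cZ^*(\Lambda)$; this is the definition of that product \cite[\S6.5]{Fu}. Every integral substack of dimension $n-j+1$ is vertical. So the pair $([\cZ^*(\Lambda)],0)$ is a well-defined arithmetic class, which we again denote by $[\cZ^*(\Lambda)]$.

For a metric $h$ on $\bm\omega$, let $\hN_h$ be $\cN$ with the metric $\|s\|^2=e^{\gamma}|s|^2/h$, where $\gamma$ is Euler's constant. Its curvature is $\Omega_h=dd^c\log h$. In the notation of \cite{BHKRY},
\begin{equation}\label{constant term}
\hN_{h_\infty/v}=\widehat{\bm\omega}^{-1}+(\Exc,-\log(Dv)).
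\end{equation}

\subsection{Divisors on special cycles}\label{ss:line bundles}

Let $\beta\in\Lambda^\vee$ and $m\in\Z-Q(\beta)$. A vector $x_1$ of a hermitian space containing $\Lambda$ has \emph{type} $(m,\beta)$ if its orthogonal projection to $\Lambda_\Q$ is $\beta$, and $Q(x_1-\beta)=m$.

We define a line bundle on $\cZ^*(\Lambda)$. \'Etale locally it is the tensor product of the bundles $\co(Z(x_1))$, over those branches $Z(x_1)$ of the special divisors for which $x_1\neq0$ has type $(m,\beta)$. If $(m,\beta)=(0,0)$ we include the factor $\hN_h$, for $x_1=0$. The other factors are metrized by the Green function
\[
\sum_{x_1}\Gamma(0,|s_{x_1}|^2/h),\qquad\Gamma(0,t)=\int_t^\infty e^{-u}\frac{du}u,
\]
summed over all nonzero $x_1\in L$ of type $(m,\beta)$. Call the result $\hL(m,\beta,h)$. For $h=h_R/v$ its metric is good, by the estimates of \S\ref{ss:estimates}. Since $\Gamma(0,t)=-\log t-\gamma+o(1)$, Lemma \ref{lem:conormal} gives an isometry
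\begin{equation}\label{adjunction}
\big(\co(Z(x_1)),\Gamma(0,|s_{x_1}|^2/h)\big)\big|_{Z(x_1)}\cong\hN_h .
\end{equation}

For $m\ge0$ let $\Lambda^+$ be the positive definite lattice generated by $\Lambda$ and a vector of type $(m,\beta)$. Thus $\Lambda^+=\Lambda+\ok\beta$ if $m=0$.

\begin{proposition}\label{prop:excess}
With the sum taken over $x_1\in L$ of type $(m,\beta)$, the class
\[
\hL(m,\beta,h)\cdot[\cZ^*(\Lambda)]-\ba\Big(\sum_{x_1\neq\beta}\Gamma(0,|s_{x_1}|^2/h)\Big)
\]
is zero if $m<0$, is $[\cZ^*(\Lambda^+)]$ if $m>0$, and is
\[
\big(\hN_h+\ba(\log[\Lambda^+:\Lambda])\big)\cdot[\cZ^*(\Lambda^+)]
\]
if $m=0$.
\end{proposition}

\begin{proof}
If $m<0$ there are no branches. If $m>0$ the claim is the associativity of refined intersections. Suppose $m=0$. The case $\beta=0$ is a definition, so assume $\beta\neq0$.

Put $Z=\cZ^*(\Lambda)$ and $Z'=\cZ^*(\Lambda^+)$. Then $Z'$ is closed in $Z$, and open in the generic fiber. Let $\hL$ be the factor of $\hL(m,\beta,h)$ belonging to $x_1=\beta$. It has a section with zero scheme $Z'$, whose norm is $1$ on the rest of the complex fiber.

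Write $\Lambda^+=\mathfrak a\oplus\Lambda_3$ and $\Lambda=\mathfrak c\mathfrak a\oplus\Lambda_3$, with $\mathfrak a$ of rank one and $\mathrm N\mathfrak c=[\Lambda^+:\Lambda]$. Branch by branch, $\cZ^*(\mathfrak c\mathfrak a)=\cZ^*(\mathfrak a)+Y$ for an effective Cartier divisor $Y$. By Lemma \ref{lem:conormal} the restriction of $Y$ to $\cZ^*(\mathfrak a)$ is $\mathrm{div}\,\overline{\mathfrak c}$. We have $[Z]=[Z']+Y\cdot[\cZ^*(\Lambda_3)]$, and $\hL\cdot[Z']=\hN_h\cdot[Z']$ by \eqref{adjunction}.

Consider an integral component of the second summand. If it is not contained in $Z'$, the section of $\hL$ and the equation of $\cZ^*(\mathfrak a)$ cut out the same divisor on it. If it is contained in $Z'$ it is vertical, and both line bundles restrict to $\cN$. So the product of $\hL$ with the second summand is the vertical class
\[
\cZ^*(\mathfrak a)\cdot Y\cdot[\cZ^*(\Lambda_3)]=Y\cdot[Z']=\mathrm{div}\,\overline{\mathfrak c}\cdot[Z']=\ba(\log\mathrm N\mathfrak c)\cdot[Z'].\qedhere
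\]
\end{proof}

\section{Green currents}\label{s:green}

We construct Green currents for an arbitrary metric on $\bm\omega$, and determine how they vary with it. For $h_\infty$ these are the currents of \cite{GS}. We express them by a Fourier transform of the Mathai--Quillen formula \cite{MQ}, in which the exponent depends linearly on the metric.

\subsection{Thom forms}\label{ss:thom}

Let $x:M_\R\to V$ be $\C$-linear, let $h$ be a metric on $\bm\omega$, and put $W=hw$. Choose a basis of $M_\R$ and a local frame of $\bm\omega$. Then $x$ gives a vector $s=(s_i)$ of holomorphic functions, and $W$ is a matrix of smooth functions. Introduce complex variables $\lambda_i$ and odd variables $\theta_i,\bar\theta_i$, and set
\[
\nabla=\partial+\sum\lambda_i\frac\partial{\partial\theta_i},\qquad
\overline\nabla=\bar\partial+\sum\bar\lambda_i\frac\partial{\partial\bar\theta_i},\qquad
\bW=\sum W_{ij}\theta_i\bar\theta_j,
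\]
\[
S=\nabla\Big(\sum\theta_is_i\Big)-\overline\nabla\Big(\sum\bar\theta_i\bar s_i\Big)+\nabla\overline\nabla\bW .
\]
The odd derivations $\nabla$ and $\overline\nabla$ anticommute, have square zero, and kill $S$. The part of $S$ of degree zero is $2i\Im\sum\lambda_is_i-\sum W_{ij}\lambda_i\bar\lambda_j$. Let $[F]$ be the coefficient of $\theta_1\bar\theta_1\cdots\theta_r\bar\theta_r$ in $F$, and put
\[
I(F)=\Big(\frac i{2\pi^2}\Big)^r\int_{\C^r}[F]\,d\lambda .
\]
Then $I\nabla=\partial I$ and $I\overline\nabla=\bar\partial I$. For a variation $\dot W$ of $W$ define
\[
\varphi(x,W)=I(e^S),\qquad\psi(x,W;\dot W)=-2\pi i\,I(\dot\bW e^S).
\]
These forms have types $(r,r)$ and $(r-1,r-1)$. The first is closed, and $\dot\varphi=dd^c\psi$. They do not depend on the basis or the frame, because a substitution $\theta\mapsto u\theta$, $\lambda\mapsto\nabla(u\theta)$ with $u$ holomorphic and invertible has Berezinian one.

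If $W$ and $\dot W$ are block diagonal, then
\begin{equation}\label{product}
\varphi=\varphi_1\wedge\varphi_2,\qquad\psi=\psi_1\wedge\varphi_2+\varphi_1\wedge\psi_2 .
\end{equation}
For $r=1$ the Gaussian integral gives $\psi=e^{-|s|^2/W}\dot W/W$ and $\varphi(0,W)=\Omega_h$, while $\varphi=dd^c\,\Gamma(0,|s|^2/W)$ where $s\neq0$. It follows that $\varphi(x,h_\infty v^{-1})e^{-2\pi\tr Q(x)v}$ is the Kudla--Millson form \cite{KM} evaluated at $xv^{1/2}$.

Let $\cD(x)\subset\cD$ be the zero locus of $s$.

\begin{lemma}\label{lem:regular}
Suppose $x$ is injective. Let $F$ be a polynomial in $\lambda,\bar\lambda,\theta,\bar\theta$ whose coefficients are smooth forms.
\begin{enumerate}
\item As a current, $I(Fe^S)$ extends to a smooth function of $w$ on the closed cone $w\ge0$. Moreover $\varphi(x,0)=\delta_{\cD(x)}$.
\item For $0\le w\le v^{-1}$, its value on a test form $\eta$ is at most
\[
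\sup\nolimits_{\mathrm{supp}\,\eta}\exp\big(-\tfrac78s^*vs/h\big)
\]
times a polynomial in the norms of $x^{\pm1}$ and $v^{\pm1}$, and in finitely many derivatives of $h^{\pm1}$, $F$ and $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pull back to the cone of negative vectors $z\in V$. There $h$ is a function, and $\sum\lambda_is_i=\langle z,x(\bar\lambda)\rangle$ is linear in $z$. Pair with a test form before integrating over $\lambda$. The result is a Fourier transform in $z$, at the frequency $x(\bar\lambda)$. The function transformed is a sum of products of a test function, a polynomial in $\lambda,\bar\lambda$, and $e^{-h(z)w(\bar\lambda,\bar\lambda)}$. The $z$-derivatives of the last factor are bounded uniformly in $\lambda$ and $w\ge0$. As $x$ is injective, the result and its $w$-derivatives decrease rapidly in $\lambda$. With Fourier inversion at $w=0$, this proves (1). It also proves (2) without the exponential factor.

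To gain that factor, note that $I(Fe^S)$ is a combination, with smooth coefficients, of derivatives of the Gaussian $\gamma_W(s)=\det(W)^{-1}e^{-s^*W^{-1}s}$. Now use
\[
\gamma_{hw}(s)=\det(1-\tfrac78wv)^{-1}\,e^{-\frac78s^*vs/h}\,\gamma_{hw'}(s),
\]
where $w'=(1-\frac78wv)^{-1}w\le8v^{-1}$.
\end{proof}

For general $x$ let $k=\dim\ker x$. Let $\bar x$ be the induced injection on $M_\R/\ker x$, let $\bar w$ be the quotient form, and put $\bar W=h\bar w$. Define
\[
g(x,W)=\Omega_h^k\wedge\int_0^1\psi(\bar x,u\bar W;\bar W)\,du .
\]
For $r=1$ and $x\ne0$ this is $\Gamma(0,|s|^2/W)$. For injective $x$ and $h=h_\infty$, formula \eqref{product} shows that it is the Green form of \cite{GS}.

\begin{lemma}\label{lem:variation}
We have $dd^cg(x,W)+\Omega_h^k\wedge\delta_{\cD(x)}=\varphi(x,W)$. If $h$ and $w>0$ depend on a parameter $t$, then
\[
\frac d{dt}g(x,W)\equiv\psi(x,W;\dot W)-\Big(\frac d{dt}\log\det(W|_{\ker x})\Big)\Omega_h^{k-1}\wedge\delta_{\cD(x)}
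\]
modulo $\partial$ and $\bar\partial$ of integrals of the currents in Lemma \ref{lem:regular}.
\end{lemma}

\begin{proof}
The first claim follows from $\dot\varphi=dd^c\psi$ and $\varphi(x,W)=\Omega_h^k\wedge\varphi(\bar x,\bar W)$. For the second, suppose first that $k=0$. We have
\[
\bW\nabla\overline\nabla\dot\bW-\dot\bW\nabla\overline\nabla\bW=\nabla(\bW\overline\nabla\dot\bW)+\overline\nabla(\dot\bW\nabla\bW).
\]
Writing $S_u$ for the exponent attached to $uW$, we deduce that
\begin{align*}
\frac d{dt}I(\bW e^{S_u})&=I\big((\dot\bW+u\bW\nabla\overline\nabla\dot\bW)e^{S_u}\big)\\
&\equiv I\big((\dot\bW+u\dot\bW\nabla\overline\nabla\bW)e^{S_u}\big)=\frac d{du}I(u\dot\bW e^{S_u}).
\end{align*}
Integrate over $0\le u\le1$.

In general put $l=\frac d{dt}\log\det(W|_{\ker x})$, and split off $\ker x$ orthogonally. The off-diagonal blocks of $\dot W$ contribute nothing to $\psi$, as one sees by multiplying $\ker x$ by $-1$. So
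\[
\psi(x,W;\dot W)=\Omega_h^k\wedge\psi(\bar x,\bar W;\dot{\bar W})+l\,\Omega_h^{k-1}\wedge\varphi(\bar x,\bar W).
\]
On the other hand $\frac d{dt}\Omega_h^k=dd^cl\wedge\Omega_h^{k-1}$, and
\[
dd^cl\wedge g(\bar x,\bar W)\equiv l\,\big(\varphi(\bar x,\bar W)-\delta_{\cD(x)}\big).
\]
The claim follows from these and the case $k=0$.
\end{proof}

\subsection{Estimates}\label{ss:estimates}

Put $H=2+\|T\|+\|v\|+\|v^{-1}\|$. Let $\kappa=\kappa(T,v)$ be the sum of the absolute values of the negative eigenvalues of $Tv$. A family of currents on $\cS^*(\C)$ depending on $(T,v,R)$ is \emph{moderate}, respectively \emph{negligible}, if its value on a test form is
\[
O\big((HR)^Ce^{-3\pi\kappa}\big),\quad\text{respectively}\quad O\big(H^Ce^{-3\pi\kappa}e^{-R/H^C}\big).
\]
We use the same words for the images under $\ba$, and for numbers. The sum of the absolute values of all eigenvalues of $Tv$ is $\tr(Tv)+2\kappa$. Hence
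\begin{equation}\label{summable}
\sum_TH^Ce^{-3\pi\kappa}|q^T|\ll(\|v\|+\|v^{-1}\|)^{C'}.
\end{equation}
From now on $\sum_x$ denotes the sum over all $x:M\to L$ with $Q(x)=T$.

\begin{lemma}\label{lem:sums}
Let $h=h_R$ and $0<w\le v^{-1}$. For each of the currents built from $\bar x$ in \S\ref{ss:thom}, the sum $\sum_x$ converges absolutely, and uniformly in $w$, to a moderate current on $\cS^*(\C)$. Summation commutes with $\partial$ and $\bar\partial$. The terms with $x\not\perp J$ make a negligible contribution on $\{y\ge R\}$.
\end{lemma}

\begin{proof}
Put $\rho=s^*vs/h_\infty\le s^*vs/h$. If $e_i$ is a basis of $M_\R$ that is orthonormal for $v^{-1}$, then $\rho/4\pi$ is the sum of the absolute norms of the projections of the $x(e_i)$ to the line $z$. So $\rho\ge4\pi\kappa$, and $e^{-7\rho/8}\le e^{-3\pi\kappa}e^{-\rho/8}$.

The sum of the majorants at $z$ of the $x(e_i)$ is $\tr(Tv)+\rho/2\pi$. On a Siegel set the majorant of $a\in L$ is $\gg\|a\|^2/y$, and it is $\gg y$ if $a\not\perp J$. Therefore
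\begin{equation}\label{majorant}
1+\rho\gg\frac{\|x\|^2}{yH^C},\qquad\text{and}\qquad1+\rho\gg\frac y{H^C}\ \text{ if }x\not\perp J.
\end{equation}
Also $\|\bar x^{-1}\|\ll\|x\|^r$, because the nonzero minors of $x$ are bounded below.

Cover a fundamental domain by a compact set and by unit boxes in the coordinates $(\xi,z_0)$. Smooth forms on $\cS^*(\C)$ have bounded derivatives in these coordinates. By Lemma \ref{lem:regular}, a box at height $y$ contributes $O((Hy)^Ce^{-3\pi\kappa})$, and the terms with $x\not\perp J$ gain a further factor $e^{-y/H^C}$. So these terms can be summed over all boxes, and Stokes' formula applies to them with no boundary term. On $\{y\ge2R\}$ the terms with $x\perp J$ are pulled back from the $z_0$-space. Their sum is thus the pullback of a moderate current on $\cB_\Phi(\C)$, and extends across the boundary as such.
\end{proof}

The same bounds hold for wedge products of such currents with the smooth forms $\varphi$ attached to orthogonal summands of $M_\R$, since the exponential factors multiply. The bound for the terms with $x\not\perp J$ also holds for $h=h_\infty$.

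\subsection{Truncated arithmetic cycles}\label{ss:truncated}

Let $h=h_R$ and $W=hw$. For $T\ge0$ let $k$ be the rank of $\ker T$, and let $\Lambda_T=M/\ker T$. Define $\cZ^*(T)=\cN^k\cdot[\cZ^*(\Lambda_T)]$, and define an operator
\[
\sE(T,W)=\hN_h^{k-1}\big(\hN_h+\ba(\log\det(w|\ker T))\big),
\]
with $\sE=1$ if $k=0$. It is the top arithmetic Chern class of the excess bundle. For any $T$ put
\begin{equation}\label{truncated}
\hZ(T,W)=\sE(T,W)\cdot[\cZ^*(\Lambda_T)]+\ba\Big(\sum_xg(x,W)\Big),
\end{equation}
omitting the first term unless $T\ge0$.

If $\cD(x)$ is nonempty, then $T\ge0$ and $\ker x=\ker T$. Lemmas \ref{lem:variation} and \ref{lem:sums} therefore show that $\hZ(T,W)$ has curvature $\sum_x\varphi(x,W)$, and that
\begin{equation}\label{variation}
\frac d{dt}\hZ(T,W)=\ba\Big(\sum_x\psi(x,W;\dot W)\Big).
\end{equation}

Now let $M=\ok e_1\oplus M_2$. The following notation will be used in the rest of the paper. We write $T_2$, $w_2$ and $x_2$ for the restrictions of $T$, $w$ and $x$ to $M_2$. Let $e_1'\in e_1+M_{2\R}$ be $w$-orthogonal to $M_2$, and put
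\[
w(e_1',e_1')=1/v_1,\qquad x_1=x(e_1),\qquad x_1'=x(e_1').
\]
Thus $v_1$ is the first diagonal entry of $v=w^{-1}$. Suppose that $T_2\ge0$ and $\ker T_2\subset\ker T$. We then put $\Lambda=\Lambda_{T_2}$, and write $T=T(m,\beta)$, where $(m,\beta)$ is the type of $e_1$. Terms involving $(m,\beta)$ are understood to be zero for all other $T$.

\begin{proposition}\label{prop:star}
We have
\begin{multline*}
\hZ(T,hw)=\sE(T_2,hw_2)\cdot\hL(m,\beta,h/v_1)\cdot[\cZ^*(\Lambda)]\\
+\ba\Big(\sum_x\varphi(x_1',h/v_1)\wedge g(x_2,hw_2)\Big).
\end{multline*}
\end{proposition}

\begin{proof}
For $0<t\le1$ let $w_t$ be obtained from $w$ by replacing $w_2$ with $tw_2$, keeping $e_1'$ and $v_1$ fixed. By \eqref{variation} and \eqref{product}, the left side has derivative
\[
\ba\Big(\sum_x\varphi(x_1',h/v_1)\wedge\psi(x_2,thw_2;hw_2)\Big).
\]
The curvature of $\hL(m,\beta,h/v_1)$ on $\cD(x_2)$ is $\sum_{x_1}\varphi(x_1',h/v_1)$. So Lemma \ref{lem:variation}, applied to $x_2$, shows that the right side has the same derivative. It suffices to compare the two sides as $t\to0$.

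By Lemmas \ref{lem:regular} and \ref{lem:sums} we may take limits term by term. The current $g(x_2,thw_2)$ tends to zero. If $x_1$ lies in the span of $x_2$, then $\bar w_t\to0$, and so $g(x,hw_t)\to0$. Otherwise $\ker x=\ker x_2$, and \eqref{product} gives
\[
g(x,hw_t)\to\Gamma(0,v_1|s_{x_1}|^2/h)\,\Omega_h^{\dim\ker x_2}\wedge\delta_{\cD(x_2)}.
\]
These limits are exactly the currents subtracted in Proposition \ref{prop:excess}, multiplied by $\sE(T_2,thw_2)$. That proposition now proves the claim unless $m=0$.

If $m=0$, the image of $\ker T$ in $M/M_2=\ok$ is an ideal of norm $[\Lambda^+:\Lambda]$. Hence
\[
\det(w_t|\ker T)=\det(tw_2|\ker T_2)\cdot\big([\Lambda^+:\Lambda]/v_1+o(1)\big).
\]
It follows that
\[
\sE(T,hw_t)-\sE(T_2,thw_2)\big(\hN_{h/v_1}+\ba(\log[\Lambda^+:\Lambda])\big)\to0,
\]
and Proposition \ref{prop:excess} again applies.
\end{proof}

\section{The boundary terms}\label{s:boundary}

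The classes $\hZ(T,h_Rw)$ need not converge as $R\to\infty$. In this section we correct them by explicit classes concentrated at the boundary, and extend Proposition \ref{prop:star} to the limit.

\subsection{Line bundles on the boundary}

Let $\hQ=(e,g_0)$ be the zero section of $E$, with the Green function that has invariant curvature and mean value zero. Then $e^*\hQ=0$. Indeed, $[2]_*$ fixes $\hQ$. It fixes $\hQ-e^*\hQ$ by the theorem of the cube, and it multiplies classes from the base by $4$. It follows that $\hQ^2=e_*e^*\hQ+\ba(g_0\,c_1(\hQ))=0$.

For $x\in L_0$ let $\hQ(x)$ be the pullback of $\hQ$ along $\langle\cdot,x\rangle:\cB_\Phi\to E$. By the theorem of the cube this is a hermitian form in $x$. We extend it to $L_{0\R}$, and denote its polarization by $\hQ(x,x')$. Let $\mathcal R$ be the algebra generated by these classes. For $G$ in $\mathcal R$ or $\mathcal R[u]$, let $G^\circ$ be the result of replacing each class by its curvature. Thus
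\[
\hQ(x)^\circ=\frac i{2\nu}\,d\langle z_0,x\rangle\wedge d\overline{\langle z_0,x\rangle}.
\]
Let $\ft\in\mathcal R$ be minus the sum of the values of $\hQ$ on an orthonormal basis of $L_{0\R}$. By \eqref{height} we have $\ft^\circ=dd^cy$.

Polarizing the identity $\hQ(x)^2=0$ shows that $\prod_i\hQ(x_i,x_i')$ is alternating in the $x_i$ and in the $x_i'$. So $\hQ(x_1)\cdots\hQ(x_j)$ is a hermitian form in $x_1\wedge\dots\wedge x_j$. For $x:M_\R\to L_{0\R}$ and a $w$-orthonormal basis $e_i$ of $M_\R$, define
\[
P_{x,w}(u)=\det(w|M)\prod_{i=1}^r\Big(\hQ(x(e_i))+\frac u{4\pi}\Big)\in\mathcal R[u].
\]
The coefficients are traces on exterior powers, and so do not depend on the basis. The constant term does not depend on $w$. The cohomological theory of such polynomials is developed in \cite{GT}. With the notation of \S\ref{ss:truncated},
\begin{equation}\label{P product}
P_{x,w}(u)=\Big(\hQ(x_1')+\frac u{4\pi v_1}\Big)P_{x_2,w_2}(u).
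\end{equation}

\subsection{Poisson summation}

Let $w=v^{-1}$, and let $x:M_\R\to L_{0\R}$ have norm $O(H^C)$. Let $\tilde x$ run over a coset of $\Hom(M,L\cap J)$ consisting of lifts of $x$ to $J^\perp$. When $x$ is integral we take the integral lifts.

\begin{lemma}\label{lem:poisson}
Let $h=h_R$ with $R\le\infty$, and let a dot denote $d/dR$. Near the boundary,
\begin{align*}
\sum_{\tilde x}\varphi(\tilde x,hw)&=P_{x,w}^\circ(dd^cf_R)+\cdots,\\
\sum_{\tilde x}\psi(\tilde x,hw;\dot hw)&=\dot f_R\cdot(P_{x,w}^\circ)'(dd^cf_R)+\cdots,
\end{align*}
where $f_\infty=y$. The omitted forms and their derivatives are $O(H^Ce^{-f_R/H^C})$, and on $\{y\ge2R\}$ they are pulled back from the $z_0$-space.
\end{lemma}

\begin{proof}
Take $M=\ok^r$; a general $M$ only changes a covolume. The vectors $s$ run over a coset of $\mathfrak b^r$. By Poisson summation, summing over them replaces $\int d\lambda$ in the definition of $I$ by $(\pi^2/\nu)^r$ times a sum over a lattice. The terms with $\lambda\neq0$ contain the factor $e^{-hw(\bar\lambda,\bar\lambda)}$, which gives the bound. To compute the term $\lambda=0$ we may take $w$ diagonal. It is then
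\[
\prod_i\frac i{2\nu}\big(ds_i\wedge d\bar s_i+w_{ii}\,\partial\bar\partial h\big)=\prod_i\Big(\hQ(x_i)^\circ+\frac{w_{ii}}{4\pi}dd^cf_R\Big)
\]
for $\varphi$. For $\psi$, one factor at a time is replaced by $w_{ii}\dot f_R/4\pi$.
\end{proof}

For integral $x$, formula \eqref{truncated} makes sense on $\cB_\Phi$, where $h_R$ and $f_R$ are constant. It defines
\[
\hZ_\Phi(x,W)=\sE(Q(x),W)\cdot[\cZ_\Phi(\bar x)]+\ba\Big(\sum_{\tilde x}g(\tilde x,W)\Big)\in\Cha^r_\C(\cB_\Phi).
\]
Formula \eqref{variation} and Proposition \ref{prop:star} hold for these classes, with the same proofs. The next result is a form of Kronecker's limit formula.

\begin{lemma}\label{lem:kronecker}
The difference $\hZ_\Phi(x,h_Rw)-P_{x,w}(\ba(f_R))$ is negligible.
\end{lemma}

\begin{proof}
We have $P_{x,w}(\ba(f_R))=P_{x,w}(0)+\ba\big(f_R\,(P^\circ_{x,w})'(0)\big)$. For constant $W$, the term $\lambda=0$ of $\sum_{\tilde x}\psi(\tilde x,W;\dot W)$ is independent of $W$ and linear in $\dot W$. For $\dot W=h_Rw$ it equals $f_R\,(P^\circ_{x,w})'(0)$. By \eqref{variation}, the derivative in $w$ of our difference is therefore negligible.

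So we may take $w$ to be a fixed form that is diagonal for a decomposition of $M$ into rank one lattices. Proposition \ref{prop:star} then writes $\hZ_\Phi(x,h_Rw)$ as a product of line bundles. By \eqref{P product} and twisting, we are reduced to $M=\ok$.

In that case $\hZ_\Phi(x,W)$ is the pullback along $\langle\cdot,x\rangle$ of the line bundle $\big(e,\sum_{b\in\mathfrak b}\Gamma(0,|s+b|^2/W)\big)$ on $E$. This holds also for $x=0$, because $\cN=\Lie(E)$. The Fourier expansion of the Green function is
\[
\frac{wf_R}{4\pi}+\frac\pi\nu\sum_{\lambda\neq0}\frac{1-e^{-W|\lambda|^2}}{|\lambda|^2}\,e^{2i\Im(\lambda s)}.
\]
It differs from $wf_R/4\pi+g_0$ by a negligible function.
\end{proof}

\subsection{The total cycles}\label{ss:total}

Let $i_{\Phi*}$ be pushforward along $\cB_\Phi\to\cS^*$, divided by the degree of this map onto its image. Forms on the boundary chart are pushed forward with the same normalization. For $G\in\mathcal R[u]$ define
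\[
\{G\}_R=i_{\Phi*}G(\ba(f_R))+\ba\big((y-f_R)\,G^\circ(dd^cf_R)\big)\in\Cha_\C(\cS^*).
\]
The function $y-f_R$ is a Green function for the boundary divisor $\cB$, supported in $\{y\ge R\}$. So $\{G\}_R$ has curvature $((\ft-u)G)^\circ(dd^cf_R)$.

Write $\sum^\partial_x$ for the sum over all $\Phi$ and all $x:M\to L_0$ with $Q(x)=T$. For $w=v^{-1}$ put
\begin{equation}\label{total}
\hZ_R(T,v)=\hZ(T,h_Rw)+\bsum_x\{G_{x,w}\}_R,\qquad G_{x,w}(u)=\frac{P_{x,w}(\ft)-P_{x,w}(u)}{\ft-u}.
\end{equation}

\begin{proposition}\label{prop:limit}
The derivative $\frac d{dR}\hZ_R(T,v)$ is the image under $\ba$ of a negligible form supported in $\{y\ge R\}$. Hence the limit
\[
\hZ^\tot(T,v)=\lim_{R\to\infty}\hZ_R(T,v)
\]
exists, and differs from $\hZ_R(T,v)$ by a negligible class. It does not depend on the function $f$.
\end{proposition}

\begin{proof}
Modulo exact currents,
\[
(y-f_R)\,dd^c\dot f_R\equiv\dot f_R\,(dd^cy-dd^cf_R-\delta_\cB).
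\]
The term $\delta_\cB$ cancels the derivative of $i_{\Phi*}G(\ba(f_R))$, and so
\[
\frac d{dR}\{G\}_R=\ba\Big(\dot f_R\cdot\big((\ft-u)G'-G\big)^\circ(dd^cf_R)\Big).
\]
For $G=G_{x,w}$ we have $(\ft-u)G'-G=-P'_{x,w}$. By \eqref{variation} and Lemmas \ref{lem:sums} and \ref{lem:poisson}, these terms cancel $\frac d{dR}\hZ(T,h_Rw)$ up to a negligible form. The same calculation applies to the linear path between two choices of $f$.
\end{proof}

Properties (1) and (3) of the introduction are clear from the definition, and (2) follows from Lemma \ref{lem:poisson}.

We make the same construction for the line bundles of \S\ref{ss:line bundles}. On the boundary component of $\cZ^*(\Lambda)$ indexed by $\Lambda\to L_0$, let $N(m,\beta)$ be the number of vectors of type $(m,\beta)$ in $L_0$. Write the change of metric from $h_R$ to $h_\infty$ as $\int_R^\infty\psi$, and apply Lemma \ref{lem:poisson} with $r=1$. This shows that the $\R$-line bundle
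\[
\hL^\tot(m,\beta,v_1)=\hL(m,\beta,h_\infty/v_1)+\frac{N(m,\beta)}{4\pi v_1}\,(\cB,0)
\]
has a good metric, and that
\begin{equation}\label{L total}
\hL^\tot(m,\beta,v_1)=\hL(m,\beta,h_R/v_1)+\frac{N(m,\beta)}{4\pi v_1}\,(\cB,y-f_R)
\end{equation}
up to a negligible function. For $\Lambda=0$, this and \eqref{constant term} prove property (4).

\begin{proposition}\label{prop:decomposition}
Fix a decomposition $M=\ok e_1\oplus M_2$ and a form $T_2$, and let $R$ be large. For $T$ extending $T_2$, the class $\hZ^\tot(T,v)$ is the sum of a negligible class and the three classes
\begin{align*}
\mathrm{I}_R(T,v)&=\sE(T_2,h_Rw_2)\cdot\hL^\tot(m,\beta,v_1)\cdot[\cZ^*(\Lambda)],\\
\mathrm{II}_R(T,v)&=\ba\Big(\sum_x\varphi(x_1',h_\infty/v_1)\wedge g(x_2,h_Rw_2)\Big),\\
\mathrm{III}_R(T,v)&=\bsum_x\Big\{\Big(\hQ(x_1')+\frac\ft{4\pi v_1}\Big)G_{x_2,w_2}\Big\}_R .
\end{align*}
The last two are moderate. The current in $\mathrm{II}_R$ is formed on $\cS(\C)$, and extended to $\cS^*(\C)$ as the limit of its truncations.
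\end{proposition}

\begin{proof}
Write $\sim$ for equality up to a negligible class, and put $W_2=h_Rw_2$. We compare $\mathrm I_R+\mathrm{II}_R$ with Proposition \ref{prop:star}. The two differ only on $\{y\ge R\}$, where we may discard the terms with $x\not\perp J$. In the remaining terms, sum first over the lifts of $x_1$. By Lemma \ref{lem:poisson}, the sum of the forms $\varphi(x_1',h_\infty/v_1)$ is a form pulled back from $\cB_\Phi(\C)$ plus a decaying one. Thus $\mathrm{II}_R$ is defined and moderate. The main term of this sum exceeds the one for $h_R$ by the smooth form $(dd^cy-dd^cf_R)/4\pi v_1$. Together with \eqref{L total}, this gives
\[
\mathrm I_R+\mathrm{II}_R-\hZ(T,h_Rw)\sim\frac1{4\pi v_1}\bsum_xU(x_2),
\]
where, with $k=\dim\ker x_2$,
\begin{multline*}
U(x_2)=i_{\Phi*}\big(\sE(T_2,W_2)\cdot[\cZ_\Phi(\bar x_2)]\big)\\
+\ba\Big(\sum_{\tilde x_2}\big((y-f_R)\,\Omega_{h_R}^k\wedge\delta_{\cD(\tilde x_2)}+(dd^cy-dd^cf_R)\wedge g(\tilde x_2,W_2)\big)\Big).
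\end{multline*}
The current $g=\sum g(\tilde x_2,W_2)$ is pulled back from $\cB_\Phi(\C)$ near the boundary. So it can be restricted to the boundary and multiplied by $y$, and
\[
(dd^cy-dd^cf_R)\wedge g\equiv\delta_\cB\wedge g+(y-f_R)\,dd^cg .
\]
Lemmas \ref{lem:variation}, \ref{lem:poisson} and \ref{lem:kronecker} now give
\[
U(x_2)=i_{\Phi*}\hZ_\Phi(x_2,W_2)+\ba\Big((y-f_R)\sum_{\tilde x_2}\varphi(\tilde x_2,W_2)\Big)\sim\{P_{x_2,w_2}\}_R .
\]
Finally, \eqref{P product} implies
\[
G_{x,w}=\frac{P_{x_2,w_2}}{4\pi v_1}+\Big(\hQ(x_1')+\frac\ft{4\pi v_1}\Big)G_{x_2,w_2}.
\]
So $\hZ_R(T,v)\sim\mathrm I_R+\mathrm{II}_R+\mathrm{III}_R$. The class $\mathrm{III}_R$ is a sum of polynomially many terms of polynomial size, and vanishes unless $T\ge0$. Hence its image under any continuous functional is moderate.
\end{proof}

\section{Modularity of divisors on special cycles}\label{s:divisors}

We now treat the term $\mathrm I_R$. Fix a positive definite integral lattice $\Lambda$ of rank $j<n$.

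\subsection{Reduction to curves}

The Weil representation of $\Gamma_0(D)$ preserves the space of functions on $\Lambda^\vee/\Lambda$. We write $\rho_\Lambda$ for the resulting unitary representation, under which the theta series $\theta_{\Lambda,\mu}(\tau)=\sum_{\beta\in\mu}q^{Q(\beta)}$ transform with weight $j$.

\begin{theorem}\label{thm:divisors}
Let $\alpha$ be a continuous functional on $\Cha_\C(\cZ^*(\Lambda))$. The number
\[
c(m,\beta,v)=\alpha\big(\hL^\tot(m,\beta,v)\cdot[\cZ^*(\Lambda)]\big)
\]
depends on $\beta$ only through its class $\mu\in\Lambda^\vee/\Lambda$. For fixed $v$ it has polynomial growth as $m\to+\infty$. The series $\sum_mc(m,\mu,v)q^m$ converge absolutely, and transform under $\Gamma_0(D)$ with weight $n-j$ and representation $\chi^n\otimes\rho_\Lambda^\vee$.
\end{theorem}

The proof occupies the rest of \S\ref{s:divisors}. By a \emph{curve} we mean a regular integral scheme of dimension one, proper over $\ok$, with a map to the stack in question whose image is not contained in the boundary. Modularity is also tested on curves in \cite{MZ}. A metrized $\R$-line bundle is \emph{flat} if its curvature is zero.

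\begin{lemma}\label{lem:curves}
There are curves $C_i\to\cZ^*(\Lambda)$, constants $c_i$, and an integrable form $\zeta$ on $\cZ^*(\Lambda)(\C)$, smooth near the boundary, such that
\[
\alpha(\hL\cdot[\cZ^*(\Lambda)])=\sum_ic_i\deg_{C_i}\hL+\int c_1(\hL)\wedge\zeta
\]
for every $\R$-line bundle $\hL$ with a good metric.
\end{lemma}

\begin{proof}
Represent $[\cZ^*(\Lambda)]$ by a rational combination of finite maps from normal integral schemes $Y$. By \eqref{boundary cycle}, a vertical $Y$ does not meet the boundary. For a horizontal $Y$, no component of a fiber lies in the boundary. The group $\mathrm{Pic}(Y)$ is finitely generated \cite[Ch.~2, \S7]{La}, so the flat classes on $Y$ form a finite dimensional real vector space.

We claim that a flat class on $Y$ with degree zero on all curves is zero. If $Y$ is vertical, this holds because a numerically trivial line bundle over a finite field is torsion. Let $Y$ be horizontal, with field of constants $F$. On the generic fiber the class lies in $\mathrm{Pic}^0\otimes\R$, and has a height function vanishing on a dense open set. Restrict it to a general complete intersection curve. Its N\'eron--Tate pairing with the points of the Jacobian is bounded, hence zero, and so the restriction is zero. Since restriction is injective on $\mathrm{Pic}^0\otimes\R$, our class is a vertical divisor with a locally constant Green function.

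The fibers of $Y$ over $\co_F$ are connected. In each fiber, subtract a multiple of that fiber so that the divisor becomes effective and omits some component. If it were still nonzero, it would have positive degree on a curve in an omitted component. So the class comes from $\co_F$. It has degree zero on a horizontal curve, and vanishes by Dirichlet's unit theorem. This proves the claim.

We can therefore choose $C_i$ and $c_i$ so that
\[
\alpha'(\hL)=\alpha(\hL\cdot[\cZ^*(\Lambda)])-\sum c_i\deg_{C_i}\hL
\]
vanishes on flat classes. On the classes $\ba(\phi)$, the functional $\alpha'$ is given by a smooth measure plus point masses in the interior. The total mass on each component is zero. So this measure is $dd^c\zeta_0$, with $\zeta_0$ integrable and smooth away from those points. The functional $\alpha'-\int c_1\wedge\zeta_0$ kills the flat classes and all $\ba(\phi)$, including those with $\phi$ decaying. By the $dd^c$-lemma it factors through $H^{1,1}$, and so is given by a closed smooth form. Add this form to $\zeta_0$.
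\end{proof}

The curvature of $\hL^\tot(m,\beta,v)$ is the sum of $\varphi(x^\flat,h_\infty/v)$ over the vectors $x^\flat\perp\Lambda$ of norm $m$ with $x^\flat+\beta\in L$. These sums are the coefficients of Kudla--Millson theta series for the space $\Lambda^\perp$, which have weight $n-j$. Their representation is $\chi^n\otimes\rho_\Lambda^\vee$, because $\Gamma_0(D)$ acts on the characteristic function of $L$ by $\chi^n$. By \eqref{majorant} and Lemma \ref{lem:poisson}, their integrals against $\zeta$ are moderate. Thus it suffices to prove the assertions of Theorem \ref{thm:divisors} for
\[
d(m,\beta,v)=\deg_C\hL^\tot(m,\beta,v),
\]
where $C\to\cZ^*(\Lambda)$ is a fixed curve.

\subsection{Changing the lattice}

We shall use the following theorem.

\begin{theorem}[\cite{BHKRY,ES}]\label{thm:input}
If $n\ge3$ and $C\to\cS^*$ is a curve, then $\sum_{m\in\Z}\deg_C\hZ^\tot(m,v)q^m$ is the Fourier expansion of a smooth function of moderate growth, which has weight $n$ and character $\chi^n$ for $\Gamma_0(D)$.
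\end{theorem}

Indeed, the series with automorphic Green functions is a holomorphic modular form by \cite[Theorem B]{BHKRY}. The difference of the two series is modular by \cite[Theorem 4.13]{ES}; see \cite[Theorem 7.4.1]{BHKRY}. Its boundary part is a Maass derivative of theta series. At each point, its archimedean part has trivial principal part, and its image under the lowering operator is a Siegel theta function \cite[Theorems 1.1--1.3]{ES}. This gives moderate growth.

After replacing $C$ by a finite cover, we may assume that all homomorphisms $A_0\to A$ over its geometric generic point are rational. Call these \emph{generic}. By \eqref{adjunction}, $d(m,\beta,v)$ is the sum of the following contributions from vectors $x_1$ of type $(m,\beta)$.
\begin{enumerate}
\item Each generic $x_1$, including $x_1=0$, contributes $\deg_C\hN_{h_\infty/v}$.
\item Each non-generic $x_1$ at a closed point $c$ contributes $\log\#k(c)$ times the length of the largest thickening of $c$ to which $x_1$ lifts.
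\item At a closed point $c$ in the boundary, each $x_1\in L_0$ contributes $\mathrm{ord}_c(\cB)\log\#k(c)/4\pi v$.
\item At a complex point, each non-generic $x_1\in L$ contributes $\Gamma(0,v|s_{x_1}|^2/h_\infty)$.
\end{enumerate}
These do not change when $x_1$ is translated by $\Lambda$. So $d(m,\beta,v)=d(m,\mu,v)$ depends only on $\mu=\beta+\Lambda$.

Let $N\ge1$, and put $\Lambda_N=\Lambda\oplus\ok^N$. Let $\ell$ be a split prime at which $\Lambda$ is self-dual. A \emph{neighbor} is a lattice $\Lambda'\subset\Lambda_{N\Q}$ that is self-dual at $\ell$ and agrees with $\Lambda_N$ at all other primes. We have $\Lambda'^\vee/\Lambda'=\Lambda^\vee/\Lambda$ and $\rho_{\Lambda'}=\chi^N\otimes\rho_\Lambda$. For $\Lambda=0$ the next result follows from the pullback formula of \cite{HSY}.

\begin{proposition}\label{prop:glue}
Each neighbor $\Lambda'$ determines a map from $C$ to the compactified model of signature $(n+N-1,1)$, along which
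\[
\deg_C\hZ^\tot(m,v)=\sum_{\beta'\in\Lambda'^\vee}d(m-Q(\beta'),\beta'+\Lambda',v).
\]
\end{proposition}

\begin{proof}
Work first over the part of $C$ that maps to the interior. As $\Lambda_\ell$ is self-dual, there is an orthogonal splitting $A[\ell^\infty]=X^\flat\times(A_0\otimes\Lambda)[\ell^\infty]$. Let $A'$ be the abelian scheme with an $\ell$-power quasi-isogeny to $A\times A_0^N$ for which
\[
A'[\ell^\infty]=X^\flat\times(A_0\otimes\Lambda')[\ell^\infty].
\]
It is principally polarized. Away from $\ell$ it inherits a Kr\"amer subsheaf, and away from $D$ that subsheaf is unique. The pair $(A_0,A')$ defines the map, which extends to $C$ by properness.

Let $x^\flat$ be a quasi-homomorphism $A_0\to A$ orthogonal to $\Lambda$, and let $\beta'\in\Lambda_{N\Q}$. Then $x^\flat+\beta'$ is a homomorphism to $A'$ if and only if $\beta'\in\Lambda'^\vee$ and $x^\flat+\beta$ is a homomorphism to $A$, where $\beta\in\Lambda^\vee$ has the same class as $\beta'$. One checks this separately at $\ell$ and away from $\ell$. It holds over every base, and for the lattices $L$ at complex points. At a boundary point it holds for the semi-abelian part of the degeneration data, and for the abelian quotient. So the vectors in (1)--(4) correspond, with the same lengths and the same $s_{x_1}$.

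It remains to compare $\cB$ and $\hN$. The quasi-isogeny is an isomorphism on the toric part and on the period lattice of the degeneration data. So it preserves the monodromy pairing, and with it $\mathrm{ord}_c(\cB)$. The Lie algebra of $A_0\otimes\Lambda'$ lies in the Kr\"amer subsheaf, so the metrized bundle $\bm\omega$ is unchanged. The divisor $\Exc$ is the zero scheme of $\overline\epsilon$, so its pullback is unchanged if $C$ does not map into it. If $C$ maps into $\Exc$, then $\co(\Exc)$ and $\bm\omega^2$ have the same degree on $C$, in both models, by \cite[Theorem C]{BHKRY}.
\end{proof}

Let $\theta_{\Lambda'}=(\theta_{\Lambda',\mu})_\mu$, regarded as a function on $\Lambda^\vee/\Lambda$. It is invariant under $\ok^\times$.

\begin{lemma}\label{lem:span}
For $\tau$ outside a discrete set, the vectors $\theta_{\Lambda'}(\tau)$, for all $N$, $\ell$ and $\Lambda'$, span the $\ok^\times$-invariant functions on $\Lambda^\vee/\Lambda$.
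\end{lemma}

\begin{proof}
Given $\beta_0\in\Lambda^\vee$, put $\beta=(\beta_0,1,0,\dots,0)\in\Lambda_N^\vee$, and call $a$ \emph{short} if $Q(a)\le Q(\beta)$. We shall find a neighbor $\Lambda'$ whose dual has only the short vectors $0$ and $\ok^\times\beta$, and a neighbor $\Lambda''$ whose dual has only the short vector $0$. Then $q^{-Q(\beta)}(\theta_{\Lambda'}-\theta_{\Lambda''})$ tends, as $v\to\infty$, to a positive multiple of the characteristic function of the orbit of $\beta_0$. The lemma follows by holomorphy.

Choose a split prime $\ell=\mathfrak l\bar{\mathfrak l}$, large in terms of $\Lambda$ and $Q(\beta)$. If $a\in\Lambda_N^\vee$ is short and not in $\kk\beta$, then $a\wedge\beta$ is nonzero, and its norm has bounded size and denominator. So $a$ and $\beta$ are independent modulo $\mathfrak l$.

Write $\Lambda_N\otimes\Z_\ell=P\oplus P^*$, where $P$ is the $\mathfrak l$-part. A subspace $U\subset P/\ell P$ with preimage $P_U$ defines a neighbor $\Lambda'$, with $\ell$-part $P_U\oplus P_U^*$. We have $\Lambda'^\vee\subset\bar{\mathfrak l}^{-1}\Lambda_N^\vee$. The latter lattice has only $N^{O(1)}$ short vectors, since each has a bounded number of nonzero coordinates.

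Let $U_0$ be a random subspace of dimension $\lfloor N/2\rfloor$, and let $U$ be spanned by $U_0$ and $\beta$. A short vector $a\notin\Lambda_N^\vee$ lies in $\Lambda'^\vee$ only if the nonzero class of $\ell a$ in $P^*/\ell P^*$ annihilates $U_0$. A short vector $a\in\Lambda_N^\vee$ outside $\kk\beta$ lies in $\Lambda'^\vee$ only if its class lies in $U$. Each of these events has probability $O(\ell^{-N/2})$. For large $N$, some $U_0$ avoids them all. As $\kk\beta\cap\Lambda_N^\vee=\ok\beta$, this gives $\Lambda'$. The same argument with $U=U_0$ gives $\Lambda''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divisors}]
The contributions (2)--(4) are nonnegative. The generic homomorphisms form a positive definite lattice, so the total contribution of (1) is $O((1+m)^C(1+|\log v|))$, and is zero for $m<0$.

Apply Proposition \ref{prop:glue} with $\Lambda'=\Lambda_1$, and evaluate the series of Theorem \ref{thm:input} at $\tau=iv$. By positivity, $\sum_m|d(m,\mu,v)|e^{-2\pi mv}$ converges, and is $O(v^{-C})$ for $v\le1$. Taking $v=1/m$ shows that $d(m,\mu,1/m)\ll m^C$. Since $d$ is nonincreasing in $v$, it has polynomial growth in $m$ for every fixed $v$.

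Let $\bff$ be the vector with components $\sum_md(m,\mu,v)q^m$. It is continuous and $\ok^\times$-invariant. By Proposition \ref{prop:glue} and Theorem \ref{thm:input}, the function $\sum_\mu\bff_\mu\theta_{\Lambda',\mu}$ has weight $n+N$ and character $\chi^{n+N}$, for every neighbor $\Lambda'$. Let $\gamma\in\Gamma_0(D)$ act on $\bff$ with weight $n-j$ and representation $\chi^n\otimes\rho_\Lambda^\vee$. Then $\bff|\gamma-\bff$ is $\ok^\times$-invariant, and pairs to zero with every $\theta_{\Lambda'}$. By Lemma \ref{lem:span} it vanishes.
\end{proof}

\section{Modularity of the generating series}\label{s:modularity}

We can now prove the main theorems. Take $M=\ok^r$, fix a continuous functional $\alpha$, and put $c(T,v)=\alpha(\hZ^\tot(T,v))$. Fix a large $R_0$. Let $b(T)=\alpha(\hN_{h_{R_0}}^k\cdot[\cZ^*(\Lambda_T)])$ if $T\ge0$ has corank $k$, and let $b(T)=0$ otherwise. Both $b$ and $c$ are invariant under $\GL(M)$.

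\subsection{Fourier--Jacobi coefficients}

By \eqref{truncated}, \eqref{total}, Lemma \ref{lem:sums} and Proposition \ref{prop:limit}, we have
\begin{equation}\label{error}
c(T,v)=b(T)+e(T,v),\qquad e(T,v)\ll H^Ce^{-3\pi\kappa},
\end{equation}
with $e(T,v)$ continuous in $v$.

Let $M=M_1\oplus M_2$ with $M_1$ of rank one. We must allow $M_1$ to be non-free, but after twisting we use the notation of \S\ref{ss:truncated}. The decomposition gives an embedding $\SL_2(\R)\subset\SU(r,r)$. This subgroup acts in the usual way on the first diagonal entry $\tau_1$ of $\tau$, and it fixes $w_2$.

For $T_2\ge0$ and $\mu\in\Lambda^\vee/\Lambda$, let
\[
\vartheta_\mu(\tau)=\sum_{\beta\in\mu}q^{T(0,\beta)}.
\]
These Jacobi theta functions transform under $\Gamma_0(D)$ with weight $j=\mathrm{rank}\,\Lambda$ and representation $\rho_\Lambda$. Note that $q^{T(m,\beta)}=e^{2\pi im\tau_1}q^{T(0,\beta)}$.

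\begin{proposition}\label{prop:FJ}
For each $T_2$, the numbers $b(T(m,\beta))$ depend only on $m$ and $\beta+\Lambda$, and grow polynomially in $m$. The sum $F_{T_2}(\tau)=\sum c(T,v)q^T$, over all $T$ extending $T_2$, converges absolutely. It satisfies \eqref{law} for $\gamma\in\Gamma_0(D)$.
\end{proposition}

\begin{proof}
The first claim follows from $\GL(M)$-invariance, \eqref{error}, Proposition \ref{prop:decomposition} and Theorem \ref{thm:divisors}. Convergence then follows from \eqref{summable}. By \eqref{summable} and dominated convergence, the negligible classes in Proposition \ref{prop:decomposition} contribute a function that tends to zero as $R\to\infty$. So it suffices to prove \eqref{law} for each of the three other contributions, with $R$ and $w_2$ fixed.

The contribution of $\mathrm I_R$ is $\sum_\mu\bff_\mu(\tau_1)\vartheta_\mu(\tau)$, where $\bff$ is the form that Theorem \ref{thm:divisors} attaches to the functional $\alpha\circ\sE(T_2,h_Rw_2)$. It satisfies \eqref{law}.

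For the other two we use the transformation law of theta series with characteristics. Let $L'$ be a self-dual lattice of rank $n'$, and let $\phi(x)e^{-2\pi Q(x)}$ be a Schwartz function on $L'_\R$ of weight $n$ for $\mathrm{SO}(2)$. Then, for fixed $x_2$, the function
\[
v_1^{(n'-n)/2}\sum_{x_1\in L'}\phi(\sqrt{v_1}\,x_1')\,q^{Q(x)}
\]
transforms under $\Gamma_0(D)$ with weight $n$ and character $\chi^{n'}$.

For $\mathrm{II}_R$ take $L'=L$ and $\phi=\varphi(\cdot,h_\infty)$, which has weight $n$ by \cite{KM}. Multiply by $g(x_2,h_Rw_2)$ and sum over $x_2$. This gives \eqref{law} as an identity of currents on $\cS(\C)$, and hence for the limits of their truncations.

For $\mathrm{III}_R$ take $L'=L_0$ and $\phi(x)=\hQ(x)+\ft/4\pi$. This is a combination of the polynomials $|\langle x,a\rangle|^2-Q(a)/4\pi$. Each of them arises from the Gaussian, which has weight $n-2$, by applying the raising operator on the line $\C a$. So $\phi$ has weight $n$.
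\end{proof}

\subsection{Convergence}

The recursion in the next proof is modeled on that of Pollack \cite{Po}.

\begin{proposition}\label{prop:growth}
We have $b(T)\ll(1+\|T\|)^C$.
\end{proposition}

\begin{proof}
For $T\ge0$ let $\Delta(T)\in\Z_{>0}$ be the determinant of $\Lambda_T$. There are finitely many $\GL(M)$-classes of bounded determinant, so
\[
B(X)=1+\max\{|b(T)|:\Delta(T)\le X\}
\]
is finite. As $\Delta(T)\ll(1+\|T\|)^r$, it suffices to show that $B$ grows polynomially.

Let $T\neq0$ satisfy $\Delta(T)\le X$, with $X$ large. Minkowski's theorem, applied to $\Lambda_T^\vee$, gives a direct summand $M_2\supset\ker T$ of corank one with
\[
\Delta(T_2)\ll X^{1-1/r}.
\]
By reduction theory we may assume that $M=M_1\oplus M_2$ lies in a fixed finite set of decompositions, and that $\|T_2\|\ll X^C$. In the rest of the proof, constants are independent of $T$ and $X$.

The semidefinite extensions of $T_2$ are the $T(m,\beta)$ with $m\ge0$. Here $m\in\Delta(T_2)^{-1}\Z$, and $\Delta(T(m,\beta))\le\max(1,m)\Delta(T_2)$. The given $T$ has $m\le X$. Write $b(m,\mu)=b(T(m,\beta))$ and $\bff_\mu(\tau_1)=\sum_mb(m,\mu)e^{2\pi im\tau_1}$. By Proposition \ref{prop:FJ}, the vector $\bff$ is holomorphic and has polynomial growth, although so far without uniformity. We have
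\[
F_{T_2}=\sum_\mu\bff_\mu\vartheta_\mu+\mathcal E,\qquad\mathcal E\ll(\|v\|+\|v^{-1}\|)^C,
\]
by \eqref{error} and \eqref{summable}.

Take $w_2$ to be $X^C$ times a fixed form, so that $\tr(T_2w_2^{-1})\le1$. The set of $\tau$ with this $w_2$ and a given $\tau_1$ is a principal homogeneous space under the real Heisenberg group attached to $M_2$. The functions $F_{T_2}$ and $\vartheta_\mu$ are invariant under its integral points. The quotient is compact, and has a fundamental domain on which $\|v^{\pm1}\|\ll X^C(v_1+v_1^{-1})$. For the invariant probability measure the $\vartheta_\mu$ are orthogonal, with common squared norm
\[
\asymp e^{-4\pi\tr(T_2w_2^{-1})}\,v_1^{-j}\,\Delta(T_2)^{-1}.
\]
Let $\sum\bg_\mu(\tau_1)\vartheta_\mu$ be the orthogonal projection of $\mathcal E$ to their span. Then
\begin{equation}\label{g bound}
\|\bg(\tau_1)\|\ll X^C(v_1+v_1^{-1})^C .
\end{equation}
The group $\Gamma_0(D)$ normalizes the integral Heisenberg group, and so commutes with this projection. Hence $\bff+\bg$ transforms under $\Gamma_0(D)$ with weight $n-j$ and a unitary representation.

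Let $\sigma$ run over representatives for $\Gamma_0(D)\backslash\SL_2(\Z)$. Let $K$ be the union of the images under these $\sigma$ of the rectangle $[0,D]+i[\frac12,1]$, and put $Y=X^C+\max_K\|\bff\|$. Write $|\sigma$ for the scalar slash operator of weight $n-j$. The norm of $(\bff+\bg)|\sigma$ has period $D$, and so is $O(Y)$ on the line $v_1=1$. By \eqref{g bound}, $\bg|\sigma\ll Y|\tau_1|^C$ for $v_1\ge1$. The function $\bff|\sigma$ is holomorphic and of polynomial growth in this half-plane, and is $O(Y|\tau_1|^C)$ on its edge. By the Phragm\'en--Lindel\"of principle the same bound holds throughout the half-plane. Periodicity now gives $(\bff+\bg)|\sigma\ll Yv_1^C$ for $v_1\ge\frac12$.

Every $\tau_1$ with $v_1\le1$ is $\SL_2(\Z)$-equivalent to a point whose imaginary part lies between $\frac12$ and $1/v_1$. Using \eqref{g bound} again, we obtain $\bff(\tau_1)\ll Yv_1^{-C}$ for $v_1\le1$. Therefore
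\begin{equation}\label{hecke}
b(m,\mu)\ll Y(1+m)^C .
\end{equation}

On $K$ we have $\|\bff\|\le\sum|b(m,\mu)|e^{-cm}$ for a fixed $c>0$. The number of pairs $(m,\mu)$ with $m$ in a unit interval is $O(X^C)$. By \eqref{hecke} there is a constant $C_1$ such that the terms with $m>C_1\log X$ contribute at most $Y/2$. The other terms have determinant $O(X^{1-1/r}\log X)$, which is at most $X^{1-1/2r}$. It follows that $Y\ll X^CB(X^{1-1/2r})$. Substituting this in \eqref{hecke} gives
\[
B(X)\le X^C\,B(X^{1-1/2r})
\]
for all large $X$. Iterating, we find $B(X)\ll X^{2rC}$.
\end{proof}

\subsection{Completion of the proofs}

\begin{lemma}\label{lem:generators}
The group $\Gamma_0^{(r)}(D)$ is generated by $\Gamma_0(D)$, embedded using the first coordinate, together with the maps $\tau\mapsto a\tau a^*+b$ for $a\in\SL_r(\ok)$ and $b\in\Herm_r(\ok)$.
\end{lemma}

\begin{proof}
We may assume $r\ge2$. Let $\Gamma'$ be the group generated. Conjugating $\left(\begin{smallmatrix}1&0\\D&1\end{smallmatrix}\right)$ by $\SL_r(\ok)$ shows that $\Gamma'$ contains all $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$ with $c\in D\cdot\Herm_r(\ok)$. So it contains congruence subgroups of two opposite maximal unipotent subgroups. As the $\Q$-rank is at least two, $\Gamma'$ has finite index \cite{Ve}.

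The congruence kernel of $\SU(r,r)$ over $\Q$ is central \cite{Rag}. It is trivial by \cite{PR}, because the group of real points is not simply connected. So $\Gamma'$ is a congruence subgroup, and it suffices to compare adelic closures.

By strong approximation, the closure of $\Gamma'$ contains, for each $p$, the $p$-adic closures of $\SL_r(\ok)$, of $\Gamma_0(D)$, and of the two unipotent groups just considered. If $p\nmid D$ these contain the integral root subgroups, which generate the hyperspecial subgroup. If $p\mid D$ they generate the closure of $\Gamma_0^{(r)}(D)$, by its Iwahori decomposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
By \eqref{error}, \eqref{summable} and Proposition \ref{prop:growth}, the series $F=\sum c(T,v)q^T$ converges absolutely and locally uniformly, and is bounded by a power of $2+\|v\|+\|v^{-1}\|$. By construction $F(a\tau a^*+b)=F(\tau)$ for $a\in\GL_r(\ok)$ and $b\in\Herm_r(\ok)$. Since $F=\sum_{T_2}F_{T_2}$, Proposition \ref{prop:FJ} gives \eqref{law} for $\Gamma_0(D)$. Now apply Lemma \ref{lem:generators}.
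\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
A linear functional on $\Ch^r_\Q(\cS^*)/N^r$ defines a continuous functional $\alpha$ that kills the image of $\ba$ and every $\cB(T,v)$. Thus $c(T,v)=\alpha(\cZ^*(T))$ is independent of $v$, and Theorem \ref{ThmB} gives the first claim. The space $N^r$ restricts to zero on $\cS$. For the last claim, choose a linear projection $\varpi:\Ch^r_\Q(\cS^*)\to N^r$, and put $\cB(T)=-\varpi(\cZ^*(T))$.
\end{proof}

\end{document}
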